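# Ordinal Maximin Shares Need Between Ω(log n) and O(log^{3/2} n) Extra Bundles

Claude

*Autonomous unpublished manuscript*

## Abstract

A 1-out-of-$d$ maximin share (MMS) allocation gives every agent at least the value she could secure by splitting the goods into $d$ bundles and keeping the worst. A question going back to Budish asks whether $d=n+1$ is always attainable for $n$ agents with additive valuations. We show that $d=n+\Omega(\log n)$ can be necessary. In fact, there are instances in which every allocation leaves $\Omega(\log n)$ agents below their MMS. We also prove that $d=n+O(\log^{3/2}n)$ always suffices, improving the $n+O(\log^2 n)$ bound of Feige and Grinberg.

## 1 Introduction

The maximin share, introduced by Budish [4], is a standard benchmark for dividing indivisible goods. An agent partitions the goods into $n$ bundles so as to maximize the value of the worst one. Even with additive valuations, it may be impossible to give all $n$ agents this value [18]. The basic question is how far the benchmark must be relaxed.

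One relaxation is multiplicative. Huang and Zhou [15] guarantee every agent $7/9$ of her MMS, and the best attainable fraction tends to $1$ as $n$ grows [10, 19].

The other relaxation, proposed by Budish himself, is ordinal. Each agent partitions the goods into $d>n$ bundles and must receive the full value of the worst one. Budish considered $d=n+1$. To our knowledge, no published result rules out this value. Table 1 summarizes the known bounds.

**Table 1.** Selected bounds for 1-out-of-$d$ MMS allocations of additive goods.

| Paper | Sufficient $d$ | Necessary $d$ |
|---|---|---|
| Kurokawa, Procaccia and Wang [18] | – | $n+1$ |
| Hosseini, Searns and Segal-Halevi [14] | $\lfloor 3n/2\rfloor$ | – |
| Akrami, Garg, Sharma and Taki [1] | $4\lceil n/3\rceil$ | – |
| Ezra and Garbuz [7] | $n+O(\sqrt{n\log n})$ | – |
| Feige and Grinberg [9] | $n+O(\log^2 n)$ | – |
| This paper | $n+O(\log^{3/2}n)$ | $n+\Omega(\log n)$ |

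The term $\log^2 n$ is familiar from bin packing, where iterated rounding loses a constant in each of $\log n$ rounds at each of $\log n$ scales of item size [16]. Better packing bounds glue small items together and compare the results by size [23, 13]. This does not transfer directly to fair division, because agents disagree about how many small goods are worth one larger good. We show that this disagreement can be partly overcome, and that it can also force a loss at every scale.

### 1.1 Our Results and Contributions

Let $k(n)$ be the least $k$ such that every additive instance with $n$ agents has a 1-out-of-$(n+k)$ MMS allocation.

**Main Result** (Theorems 3.1 and 6.1). *We have $k(n)=\Omega(\log n)$ and $k(n)=O(\log^{3/2}n)$.*

Both bounds also apply to the number of agents who must forgo their exact MMS. Any prescribed $n-O(\log^{3/2}n)$ agents can receive their full MMS, while some instances leave $\Omega(\log n)$ agents short in every allocation. The upper bound is an existence result, and we do not close the gap between the two exponents.

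**Trading between scales.** Fix an exchange rate between two groups of goods. Every agent accepts the exchange in at least one direction. If the groups have comparable total price, we can plan a small volume of trade in a direction that enough agents accept. Raising or lowering this volume then moves rounding errors either way. A network of such trades lets many scales share one reserve of spare goods.

**Prices and mixtures of networks.** The choice of network depends on prices, and prices depend on the planned trades. A fixed-point argument resolves this circularity, but it produces a convex combination of networks. We round with respect to this combination using the log-concavity of Gaussian measure.

**Losing a constant at every scale.** The lower bound uses $\Theta(\log n)$ types of agents. Each type other than the majority relies, in its own partition, on large batches of tiny goods of one scale. A rigid system of larger goods ensures that a nearly complete allocation frees less than one batch at each scale. These leftovers cannot be pooled.

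### 1.2 Related Work

Schwerdtfeger [24] proved that $d=n+1$ suffices for four agents. For multiplicative guarantees, the best impossibility bounds are $20/21$ [8] and, for large $n$, $1-\Omega(1/\log n)$ [11].

**Rounding.** Feige and Grinberg [9] round the uniform distribution over MMS bundles while preserving loads at selected checkpoints. We use the same device locally. The link between packing and prefix discrepancy is due to Eisenbrand, Pálvölgyi and Rothvoß [6]. Our separation of concentrated and spread parts of bundles follows an idea of Rothvoss [23] and Hoberg and Rothvoss [13]. Equilibrium prices already appear in Budish's work [4].

**Impossibility constructions.** Perturbing a common valuation that has few balanced partitions, such as the rows and columns of a grid, goes back to [18, 12]. Levels of goods with geometric multiplicities appear in [11]. Unbounded additive integrality gaps for bin packing were recently proved in [20, 5]. Our construction does not use those results.

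## 2 Preliminaries

An instance has agents $[n]$, goods $M=[m]$, and nonnegative additive valuations $v_i$. Logarithms are in base $2$.

**Definition 2.1.** The share $\mathsf{MMS}_i^d$ is the maximum, over partitions of $M$ into $d$ bundles, of the least value of a bundle to agent $i$. An allocation $(B_1,\dots,B_n)$ is a *1-out-of-$d$ MMS allocation* if $v_i(B_i)\ge \mathsf{MMS}_i^d$ for all $i$.

An instance is *ordered* if $v_i(1)\ge\dots\ge v_i(m)$ for all $i$.

**Lemma 2.2** ([3, 2]). *Sorting each agent's values gives an ordered instance with the same shares. Every allocation of this instance can be converted into an allocation of the original instance in which no agent is worse off.*

For $z\in\mathbb R^M$, write $z(I)=\sum_{g\in I}z(g)$. Write $z\preceq z'$ if $z([g])\le z'([g])$ for every $g$. A *request* is a multiset of goods, viewed as a vector. Valuations extend linearly to vectors.

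**Lemma 2.3.** *In an ordered instance, if requests $z_1,\dots,z_n$ satisfy $\sum_i z_i\preceq\mathbf 1_M$, then some allocation gives every agent $i$ value at least $v_i(z_i)$.*

*Proof.* List all requested copies by nondecreasing index. The $r$th copy has index at least $r$. Replace it by good $r$. ∎

**Lemma 2.4.** *Let $D\ge3$. If every ordered $n$-agent instance with at most $D^3$ goods has a 1-out-of-$(D-2)$ MMS allocation, then every $n$-agent instance has a 1-out-of-$D$ MMS allocation.*

*Proof.* Assume that the instance is ordered and $m>D^3$. Let $Y=M\setminus[D^3]$. Divide the goods after position $D^3-D^2$ into $D^2$ packets by their indices modulo $D^2$. Among these goods, each member of a run of $D^2$ consecutive goods is worth at least the average of the next run. Thus every packet is worth at least $v_i(Y)/D^2$.

Take an optimal $D$-partition of agent $i$. Discard two bundles, including one with at least $D^2$ goods outside $Y$ and one with the largest value in $Y$. Replace the $r$th remaining good outside $Y$ by good $r$. This uses only the first $D^3-D^2$ goods and loses no value.

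In each remaining bundle $S$, replace $S\cap Y$ by $\lceil D^2v_i(S\cap Y)/v_i(Y)\rceil$ packets, or by none if $v_i(Y)=0$. At most $D^2(1-1/D)+D=D^2$ packets are needed.

Treating packets as goods therefore gives an instance with $D^3$ goods whose 1-out-of-$(D-2)$ shares are at least the original 1-out-of-$D$ shares. Apply Lemma 2.2. ∎

### 2.1 Rounding Tools

Let $\gamma$ be standard Gaussian measure on $\mathbb R^\nu$. A *slab* is a set $\{y:|\langle a,y\rangle|\le1\}$. Elementary estimates show that its measure is at least
$$\max\big\{(1+\|a\|_2^2)^{-2},\ 1-2e^{-1/(2\|a\|_2^2)}\big\}.\tag{1}$$
We use four published results.

- **Šidák's lemma** [25]. The measure of an intersection of finitely many slabs is at least the product of their measures.
- **Log-concavity** [21]. For compact convex sets $\mathcal K_\tau$ and convex weights $\beta_\tau$, we have $\gamma(\sum_\tau\beta_\tau\mathcal K_\tau)\ge\prod_\tau\gamma(\mathcal K_\tau)^{\beta_\tau}$.
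- **Partial coloring** (a special case of [22, Theorem 6]). For every $a>0$ there is $C_0$ with the following property. If $\mathcal K\subseteq\mathbb R^\nu$ is symmetric and convex, $\gamma(\mathcal K)\ge e^{-a\nu}$, and $H$ is a subspace of dimension at least $0.3\nu$, then some $y\in C_0\mathcal K\cap H\cap[-1,1]^\nu$ has at least $0.2\nu$ coordinates in $\{-1,1\}$.
- **Two-way rounding** [17]. Given real numbers and two orderings of them, each number can be rounded up or down so that every prefix sum in both orderings changes by less than $1$.

**Lemma 2.5.** *Let $B$ be a nonnegative matrix with $\nu$ columns, each of sum $O(1)$. There are slabs whose measures have product at least $e^{-O(\nu)}$ and on whose intersection $\|y\|_\infty\le1$ and every prefix sum of $By$ is $O(1)$ in absolute value.*

*Proof.* Scale the column sums to be at most $1$. Spread the mass of row $r$ uniformly over $(r-1,r]$. Cut the resulting interval into $2^t$ segments of equal mass, where $\nu\le2^t<2\nu$. Each segment has mass at most $1$.

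For each dyadic union $I$ of $2^u$ segments, let $a_I$ list the masses of the columns in $I$. Then $\|a_I\|_2^2\le2^u$. Impose $|\langle a_I,y\rangle|\le2^{-u}$ for all such $I$, and impose $\|y\|_\infty\le1$.

A prefix consists of at most one dyadic union of each length and part of one segment, so its sum is at most $3$ in absolute value. By (1), the product of the measures is at least $4^{-\nu}\prod_{u\le t}(1+8^u)^{-2^{t-u+1}}=e^{-O(\nu)}$. ∎

## 3 The Guarantee and the Fractional Allocation

**Theorem 3.1.** *There is a constant $C^*$ such that every ordered instance with $d\ge2$, $m\le(d+2)^3$ and $n\le d-C^*\log^{3/2}d$ has a 1-out-of-$d$ MMS allocation. Consequently, $k(n)=O(\log^{3/2}n)$.*

The second statement follows from the first by Lemma 2.4. Sections 3–5 prove the first. Set
$$\lambda=\lceil\sqrt{\log d}\,\rceil,\qquad \Lambda=2^\lambda,\qquad \theta=1/\Lambda,\qquad W=\Lambda^3,\qquad K=C\lambda^2,$$
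where $C$ is a large absolute constant. Constants hidden by $O(\cdot)$ do not depend on $C$. We choose $C^*$ after $C$, and by enlarging $C^*$ we may assume that $d$ is large. In particular, $\Lambda$ exceeds every fixed power of $\lambda$ used below.

Fix an optimal $d$-partition $\mathbf P^i$ for each agent $i$. An *option* is a pair $(i,S)$ with $S\in\mathbf P^i$. A *selection* $z$ gives each agent a probability distribution over her options. Its *load* is $L(z)=\sum_{i,S}z_{i,S}\mathbf 1_S$.

A *price* is a nonincreasing vector $p\ge0$ with $p(M)=d$. It defines positive *weights* $\pi(g)=p(g)+1/m$. Let $\varphi(t)=\min\{1,(5-t)^+\}$, and define
$$x_{i,S}=\frac{\varphi(\pi(S))}{\sum_{S'\in\mathbf P^i}\varphi(\pi(S'))},\qquad h=\frac1d\sum_{i,S}\big(1-\varphi(\pi(S))\big)\pi(S).$$
The selection $x=x(p)$ avoids heavy bundles, and $h$ measures the weight it avoids.

**Lemma 3.2.** *The selection $x(p)$ is continuous in $p$ and is supported on bundles with $\pi(S)<5$. Moreover,*
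$$\varphi(\pi(S))/d\le x_{i,S}\le2/d,\qquad \langle p,L(x)\rangle\le n+1-h/2.$$

*Proof.* Let $h_i$ be agent $i$'s contribution to $h$. Let $h_i'=\frac1d\sum_S(1-\varphi(\pi(S)))$ and $a=(d+1)/d\le2$. Since $\varphi=1$ on $[0,4]$, we have $h_i'\le h_i/4\le a/4\le1/2$. Hence the denominator of $x_{i,S}$ lies in $[d/2,d]$.

The expected weight of agent $i$'s bundle is $(a-h_i)/(1-h_i')\le a-h_i/2$. Sum over the agents and use $p\le\pi$. ∎

The *concentration* of a set $I$ above a threshold $t\ge0$ is
$$\mu_t(I)=\sum_{i,S}x_{i,S}\big(\pi(S\cap I)-t\big)^+.$$
Adding a good $g$ to $I$ raises this by at most $2\pi(g)$. For disjoint sets $I_1,\dots,I_r$ with union $I$,
$$\mu_{rt}(I)\le\sum_a\mu_t(I_a)\le\mu_t(I).\tag{2}$$

## 4 Trading Networks

### 4.1 Validity of Networks

**Definition 4.1.** A *network* $\tau$ consists of the following data.

- A partition of $M$ into intervals called *scales*. Each has a *size*, which is a power of two. Sizes strictly decrease along $M$.
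- Disjoint intervals called *ports*, each contained in a scale of size at most $\theta$.
- An arrangement of all the ports into *lists*.
- A directed *link* between every two consecutive ports of a list, from a *source* to a *target*.

For an interval $I$ within a scale, let $s_I$ be the size of that scale, and put
$$b(I)=\mathbf 1_{\min I}/s_I,\qquad \bar b(I)=\mathbf 1_{\max I}/s_I.$$
Note that $\bar b(I)\preceq b(I)$.

A *trade* on a link $J\to J'$ has *volume* $\sigma=\max\{s_J,s_{J'}\}\le\theta$. It removes $\sigma/s_J$ goods of $J$ from one agent's request and adds $\sigma/s_{J'}$ copies of the good $\min J'$. The request changes by a vector $\preceq\sigma(b(J')-\bar b(J))$.

Agent $i$ is *willing* to use the link if $v_i(b(J))\le v_i(b(J'))$. In that case a trade does not lower her value. The *stock* of the link under a selection $z$ is
$$\sum_{i\text{ willing}}\ \sum_S z_{i,S}\big(\pi(S\cap J)-\sigma+s_J\big)^+.$$

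The *reserve* of a network is $r(\tau)=r_0(\tau)+r_1(\tau)$, where
$$r_0(\tau)=K\sum_{\text{scales }I:\ \theta\le s_I\le8}b(I)\ +\ C\lambda\sum_{\text{scales }I:\ s_I<\theta}b(I),$$
$$r_1(\tau)=K\sum_{J\text{ last in its list}}b(J)\ +\ K\sum_{\text{links }J\to J'}\big(b(J')+b(J)-2\bar b(J)\big).$$
The first part will absorb local rounding errors. The second accounts for trades.

**Definition 4.2.** A network is *valid* at a price $p$ if the following conditions hold.

- **(V1)** Every good $g$ in a scale of size $s$ satisfies $s/2\le\pi(g)\le s$.
- **(V2)** Every port satisfies $W\le\mu_\theta(J)\le2W$.
- **(V3)** If an interval $I$ lies in a scale of size at most $\theta$ and contains no port, then $\mu_{2\lambda^2\theta}(I)\le4\lambda^2W$.
- **(V4)** Every link has stock at least $\Lambda$ under $x(p)$.
- **(V5)** $\langle p,L(x(p))+r(\tau)\rangle\le d$.

By (V1), all sizes lie in $[1/m,2(d+1)]$, so there are $O(\lambda^2)$ possible sizes.

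**Lemma 4.3.** *At every price, some network is valid.*

*Proof.* Form the scales by rounding each weight up to a power of two. This gives (V1).

*Ports.* Scan each scale of size at most $\theta$, closing a *piece* as soon as its concentration $\mu_\theta$ reaches $W$. Every closed piece satisfies (V2), and the remainder has concentration below $W$. Group the closed pieces into blocks of $\lambda^2$ consecutive pieces, and put everything left over into one last block.

The *drop* of a piece $J$ is $\langle p,b(J)-\bar b(J)\rangle$. In each block except the last, choose a piece of least drop as the port. The drops within a scale sum to at most $1$. Therefore the drops of all ports, over all scales, sum to $O(1)$. An interval containing no port meets at most two blocks, so (2) gives (V3).

*Lists when $h\ge\lambda^5$.* Use one list for each scale, in the order of the goods. Direct each link toward the earlier port. Every agent is willing, so the stock is $\mu_0(J)\ge W$.

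*Lists when $h<\lambda^5$.* Put ports in the same list when they have the same value of $\lfloor\log_\Lambda\pi(J)\rfloor$. Since $W/2\le\pi(J)\le d+1$, there are $O(\lambda)$ lists. Sort each list by $\langle p,b(J)\rangle$.

Consider consecutive ports $J,J'$, named so that $s_J\le s_{J'}$. If the agents willing to use $J\to J'$ contribute at least $W/2$ to $\mu_\theta(J)$, choose that direction. Its stock is at least $W/2$.

Otherwise choose $J'\to J$. Every agent is willing in at least one direction, so the set $E$ of agents willing to use this link contributes at least $W/2$ to $\mu_\theta(J)$. One agent contributes at most $2\pi(J)/d$, so $|E|\ge Wd/(4\pi(J))$. Here $\sigma=s_{J'}$, and Lemma 3.2 shows that the stock is
$$\sum_{i\in E}\sum_Sx_{i,S}\,\pi(S\cap J')\ \ge\ \frac{|E|\,\pi(J')}{d}-h\ \ge\ \frac W{4\Lambda}-\lambda^5\ \ge\ \Lambda.$$
This proves (V4) in both cases.

*Cost.* Every $\langle p,b(I)\rangle$ lies in $[0,1]$, so $\langle p,r_0\rangle=O(C\lambda^3)$. The cost of a link is $K\langle p,b(J')-b(J)\rangle$ plus $2K$ times the drop of its source. The absolute values of the first terms telescope along each sorted list. Thus $\langle p,r_1\rangle$ is $O(K)$ times the number of lists.

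If $h\ge\lambda^5$, the reserve costs $O(C\lambda^4)\le h/2$. Otherwise it costs $O(C\lambda^3)\le d-n-1$. In both cases Lemma 3.2 gives (V5). ∎

### 4.2 An Equilibrium

**Lemma 4.4.** *There are a price $p$, at most $m+1$ networks $\tau$ valid at $p$, and convex weights $\beta_\tau$ such that*
$$L(x(p))+\sum_\tau\beta_\tau r(\tau)\preceq\mathbf 1_M.\tag{3}$$

*Proof.* Only finitely many networks are ever valid. Each is valid on a closed set of prices, and its reserve does not depend on the price. Hence
$$\Gamma(p)=\operatorname{conv}\{r(\tau):\tau\text{ is valid at }p\}$$
has a closed graph. Its values are nonempty by Lemma 4.3.

On the product of the set of prices and the convex hull of all these reserves, apply Kakutani's theorem to
$$(p,r)\ \mapsto\ \Big(\operatorname*{argmax}_{p'}\ \langle p',L(x(p))+r\rangle\Big)\times\Gamma(p).$$
At a fixed point, (V5) gives $\langle p',L(x(p))+r\rangle\le d$ for every price $p'$. Taking $p'=(d/g)\mathbf 1_{[g]}$ proves (3). Carathéodory's theorem bounds the number of networks. ∎

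## 5 Rounding

Fix the price and networks of Lemma 4.4, and write $x=x(p)$. The networks may have different ports, so we first define a partition common to all of them.

Let $\hat s_g$ be $\pi(g)$ rounded up to a power of two. Goods with equal $\hat s_g$ form a *standard scale*. A good is *small* if $\hat s_g\le\theta/2$. Put $\theta'=4\lambda^2\theta$.

Scan each standard scale of small goods, closing a *full cell* as soon as its concentration $\mu_{\theta'}$ exceeds $8\lambda^2W$. The remainder of the scale is also called a cell. Every cell $Q$ satisfies $\mu_{\theta'}(Q)\le9\lambda^2W$. Let $\mathcal Q$ be the set of full cells, and let $\hat s_Q$ be the common value of $\hat s_g$ on $Q$.

A cell meets at most two scales of any network $\tau$, of sizes $\hat s_Q$ and $2\hat s_Q$. By (2) and (V3), every $Q\in\mathcal Q$ therefore contains a port of $\tau$. Choose one such port $J_\tau(Q)$, and let $c_\tau(Q)\in\{1,2\}$ be its size divided by $\hat s_Q$.

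Concatenating the lists of $\tau$ orders these ports, and hence orders $\mathcal Q$. For $\xi\in\mathbb R^{\mathcal Q}$, let $\|\xi\|_\tau$ be the largest absolute prefix sum of $(c_\tau(Q)\xi(Q))_Q$ in this order.

### 5.1 Choosing One Bundle per Agent

**Lemma 5.1.** *There is an integral selection $x^*$, supported within the support of $x$, such that $\Delta=L(x^*)-L(x)$ has the following properties.*

1. *For every interval $I$, $\ |\sum_{g\in I}\hat s_g\Delta(g)|=O(\lambda^2)$.*
2. *For every prefix $I$ of a cell $Q$, $\ |\hat s_Q\Delta(I)|=O(\lambda)$.*
3. *The vector $\varepsilon=(\hat s_Q\Delta(Q))_{Q\in\mathcal Q}$ equals $\sum_\tau\beta_\tau\xi_\tau$, where $\|\xi_\tau\|_\infty=O(\lambda)$ and $\|\xi_\tau\|_\tau=O(\lambda^2)$.*
4. *Every link of every network has stock at least $\Lambda/2$ under $x^*$.*

*Proof.* Identify good $g$ with the interval $(g-1,g]$. An option $o=(i,S)$ places mass $\hat s_g$ uniformly on each $g\in S$. Options in the support of $x$ have total mass below $10$.

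Call the mass of $o$ in a cell $Q$ *concentrated* if $\pi(S\cap Q)\ge2\theta'$, and *spread* otherwise. An option has less than $4\theta'$ spread mass in any cell. The concentrated mass in $Q$, weighted by $x$, is at most $4\mu_{\theta'}(Q)\le2^{4\lambda}$.

Start with $z=x$. An option is *floating* if $0<z_o<1$. The *floating mass* in a set is the mass of the floating options there, weighted by $z$. In a round with $\nu$ floating options, we replace each floating $z_o$ by $z_o(1+y_o)$ for some $y\in[-1,1]^\nu$. We choose $y$ in the intersection of a subspace and a convex body.

**The subspace.** Define $H$ by three families of equations.

First, each agent's probabilities must keep their sum. This takes at most $\nu/2$ equations.

Second, cut the line into segments with floating spread mass exactly $100$, followed by a remainder with less. The round must preserve the spread mass of each full segment. This takes at most $\nu/10$ equations.

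Third, let $F(Q)$ be the sum of the concentrated masses of the floating options in $Q$, *without* the weights $z_o$. This quantity never increases. While $F(Q)\ge100$, the *level* of $Q$ is the largest integer $u\le4\lambda$ with $100\cdot2^u\le F(Q)$. In the first round, and whenever the level drops, cut $Q$ into $2^u$ segments of equal floating concentrated mass. Each round must preserve the concentrated mass of the current segments. Once $F(Q)<100$, the cell is *released* and has no equations. This family has at most $\sum_QF(Q)/100\le\nu/10$ equations.

Thus $\dim H\ge0.3\nu$.

The third family already controls the concentrated mass. When a segment is created, its floating concentrated mass is at most $200$. At level $4\lambda$ this follows from the initial bound $2^{4\lambda}$, and at lower levels from $F(Q)<200\cdot2^u$. Masses remain nonnegative. Hence the concentrated mass of a prefix of $Q$ changes by at most $200$ over the *entire* time spent at one level, and by at most $100$ after release. Its final change is therefore $O(\lambda)$ for a prefix of $Q$, and $O(1)$ for $Q$ itself.

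**Slabs common to all networks.** Apply Lemma 2.5 to the matrix with entries $z_o\hat s_g\mathbf 1_S(g)$, whose rows are the goods.

Next, let $I$ be a prefix of a cell. Remove from $I$ all full spread segments that it contains. Let $a_I(o)$ be $z_o$ times the spread mass of $o$ in what remains. For $y\in H$, the spread mass in $I$ changes by $\langle a_I,y\rangle$. The entries of $a_I$ are at most $4\theta'$ and sum to at most $200$, so $\|a_I\|_2^2\le800\theta'$. Impose $|\langle a_I,y\rangle|\le\lambda^{-2}$.

Finally, every stock has the form $f(z)=\sum_of_oz_o$, with $0\le f_o\le5$ on the support. The vector $(f_oz_o)_o$ has squared norm at most $5f(z)$. Require the stock to change by at most $\lambda^2\sqrt{5f(z)}$.

The last two families contain $O(m^2)$ slabs. By (1), each has measure at least $1-2e^{-\lambda^4/2}$, so the product of their measures is at least $1/2$.

**Slabs for one network.** For $y\in H$, the change in $(\hat s_QL(z)(Q))_{Q\in\mathcal Q}$ is $Ay$, where row $Q$ of $A$ is $a_Q$, plus the $z$-weighted concentrated masses if $Q$ is released. The matrix $A$ is nonnegative and has column sums at most $10$.

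We average this change over many cells before dividing it among the networks. Split the order of $\tau$ into groups of $\lambda^2$ consecutive cells and a shorter remainder. For $Q$ in a full group $G$, define
$$(D_\tau\xi)(Q)=\frac1{\lambda^2c_\tau(Q)}\sum_{Q'\in G}c_\tau(Q')\xi(Q').$$
Set $(D_\tau\xi)(Q)=0$ on the remainder. The vector $\xi-D_\tau\xi$ has weighted sum zero on each full group. Consequently,
$$\|\xi-D_\tau\xi\|_\infty\le3\|\xi\|_\infty,\qquad\|\xi-D_\tau\xi\|_\tau\le6\lambda^2\|\xi\|_\infty.\tag{4}$$

Let $D=\sum_\tau\beta_\tau D_\tau$. Its entries are at most $2/\lambda^2$ and its column sums are at most $2$. Hence $DA$ has entries at most $20/\lambda^2$ and column sums at most $20$. The squared entries of $\lambda DA$ therefore sum to at most $400\nu$. By (1), the slabs expressing $\|DAy\|_\infty\le1/\lambda$ have measures with product at least $e^{-O(\nu)}$. Lemma 2.5 supplies further slabs that enforce $\|DAy\|_\tau=O(1)$.

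Let $\mathcal K_\tau$ be the intersection of these slabs with the common ones. Šidák's lemma gives $\gamma(\mathcal K_\tau)\ge e^{-O(\nu)}$. By log-concavity, the same bound holds for $\mathcal K=\sum_\tau\beta_\tau\mathcal K_\tau$.

**The rounds.** Partial coloring gives $y\in H\cap[-1,1]^\nu$ of the form $y=\sum_\tau\beta_\tau y_\tau$ with $y_\tau\in C_0\mathcal K_\tau$. By convexity, $y$ satisfies the common slabs up to the factor $C_0$. After negating $y$ if necessary, at least $\nu/10$ of its coordinates equal $-1$, and those options disappear. The selection is therefore integral after $O(\log(nd))=O(\lambda^2)$ rounds.

Summing over the rounds proves (1) of the lemma. The spread mass of a prefix of a cell changes by $O(1)$ in total. Together with the bounds on concentrated mass, this proves (2) of the lemma and shows that $\|\varepsilon\|_\infty=O(1)$. For the third property, take
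$$\xi_\tau=(\varepsilon-D_\tau\varepsilon)+\sum_{\text{rounds}}DAy_\tau.$$
These vectors average to $\varepsilon-D\varepsilon+D\varepsilon=\varepsilon$. Inequalities (4) and the slabs give the required norms.

Finally, the square root of each stock falls by $O(\lambda^2)$ per round. It falls by $O(\lambda^4)=o(\sqrt\Lambda)$ in total, which proves the fourth property. ∎

### 5.2 Executing the Trades

*Proof of Theorem 3.1.* Give each agent her bundle in $x^*$ as an initial request. We modify the requests by trades of willing agents and then apply Lemma 2.3.

**Fractional trades.** Consider a list $J_1,\dots,J_\ell$ of a network $\tau$. Assign the number $c_\tau(Q)\xi_\tau(Q)$ to each chosen port $J_\tau(Q)$, and assign zero to the other ports. Let $F_t$ be the sum of the first $t$ numbers in the list. For large $C$, Lemma 5.1 gives $|F_t|\le K$.

Give the link between $J_t$ and $J_{t+1}$ total volume $K+F_t$ if it points forward, and $K-F_t$ otherwise. Each volume lies in $[0,2K]$. If this link is $J\to J'$, its volume times $b(J')-\bar b(J)$ is
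$$\preceq\ K\big(b(J')+b(J)-2\bar b(J)\big)+F_t\big(b(J_{t+1})-b(J_t)\big).$$
Summation by parts gives
$$\sum_{t<\ell}F_t\big(b(J_{t+1})-b(J_t)\big)=F_\ell\, b(J_\ell)-\sum_{t\le\ell}(F_t-F_{t-1})\,b(J_t).$$

Multiply all volumes in $\tau$ by $\beta_\tau$. Let $V$ be the sum, over all links $J\to J'$ of all networks, of the volume times $b(J')-\bar b(J)$. We obtain
$$\Delta+V\preceq\Delta'+\sum_\tau\beta_\tau r_1(\tau),\qquad\text{where }\ \Delta'=\Delta-\sum_{\tau,Q}\beta_\tau\frac{\xi_\tau(Q)}{\hat s_Q}\mathbf 1_{\min J_\tau(Q)}.\tag{5}$$

**Integral trades.** A link's total volume divided by $\sigma$ is a fractional number of trades. Group the links of all networks by the pair $(s_J,s_{J'})$. There are $O(\lambda^4)$ groups. In each group, apply two-way rounding to the numbers of trades, ordered once by $\max J$ and once by $\min J'$.

Let $V^*$ be the resulting version of $V$. Any port meeting $[g]$ has size at least $\pi(g)$. Hence each group changes $V([g])$ by at most $2\theta/\pi(g)$, and
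$$|(V^*-V)([g])|\le1/\pi(g).\tag{6}$$
The left side is zero if $\pi(g)>\theta$.

**Availability.** Fix a port $J$. By (2) and (V2), it contains at most two ports of any one network, so it meets at most four.

Extend $J$ to the right as far as the last good of any port that meets it. The resulting interval $J^+$ is covered by two ports, so it meets at most eight ports of each network. Each port is the source of at most two links. Thus the links whose source ends in $J^+$ have total volume at most $32K$ before rounding, and at most $32K+O(\lambda^4\theta)<\Lambda/2$ afterwards. These links include all those that can remove goods from $J$.

Execute the trades in any order, removing only goods of the original bundles. A trade removes weight at most its volume. By Lemma 5.1, the stock of every link, computed on the original goods still present, therefore stays positive. So some willing agent holds weight greater than $\sigma-s_J$ in its source $J$. She holds at least $\sigma/s_J$ goods there and can make the next trade.

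**Feasibility.** For a good $g'$ with $\pi(g')<5$, let $\psi(g')=\lambda/\pi(g')$ if it is small, and $\psi(g')=\lambda^2/\pi(g')$ otherwise. Set $\psi(g')=0$ if $\pi(g')\ge5$. Let $\Psi(g)=\max_{g'\le g}\psi(g')$. By (V1), every network satisfies
$$r_0(\tau)([g])\ge C\,\Psi(g)/2.$$

The vector $\Delta'$ vanishes on goods of weight at least $5$ and sums to zero on each full cell. By Lemma 5.1, its prefix sums within a standard scale of size $s$ are $O(\lambda/s)$ if the goods are small, and $O(\lambda^2/s)$ otherwise. Summing the geometric series over the scales gives $|\Delta'([g])|=O(\Psi(g))$.

Together with (6), this shows that $\Delta'+V^*-V\preceq\sum_\tau\beta_\tau r_0(\tau)$ for large $C$. By (5) and (3), the sum of the final requests is
$$\preceq\ L(x)+\Delta+V^*\ \preceq\ L(x)+\sum_\tau\beta_\tau r(\tau)\ \preceq\ \mathbf 1_M.$$
Each request is worth at least $\mathsf{MMS}_i^d$ to its owner. Lemma 2.3 completes the proof. ∎

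## 6 Lower Bound and Discussion

**Theorem 6.1.** *For every sufficiently large $d$, there is an additive instance with $d$ agents and $O(d)$ goods in which every allocation gives $\Omega(\log d)$ agents less than their MMS. Consequently, $k(n)=\Omega(\log n)$.*

For the second statement, take $d=n+\lfloor c'\log n\rfloor$ with a small constant $c'>0$, and keep any $n$ of the agents. This section is independent of Sections 3–5 and has its own notation.

### 6.1 The Instance

Let $R=\lfloor c\log d\rfloor$, where $c>0$ is small enough that every quantity written as $2^{O(R)}$ below is at most $d^{0.1}$. Put $U=5R$ and $\zeta=1/100$. Let $A$ be the largest multiple of $2^{U+2}36^R$ with $2A\le d$. Define $A_u=A/2^u$ and $T=A_U/4$. For $j\in[R]$, set
$$u_j=2(R-j)+2,\qquad q_j=A_{u_j}/2^j=A\,2^{j-2R-2},\qquad \kappa_j=\frac{\zeta\,2^j}{2A}.$$
Also set $\kappa_0=0$.

Let $G=\mathbb Z_6\times\mathbb Z_6$ be a grid. A *line* is a row or a column. Columns $0,1,2,3$ are *low*, and columns $4,5$ are *high*. Even columns have sign $+1$, and odd columns have sign $-1$.

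**Goods.** There are four kinds.

- *Body goods.* Each level $u\in\{0,\dots,U\}$ has $9A_u$ goods. They carry labels in $G^R$, with every label occurring equally often.
- *Heads.* There are $A_u$ copies of $H_u$ for each $u\in\{0,\dots,U\}$.
- *Rare goods.* These are $a_1,\dots,a_T$, $b_1,\dots,b_T$, and $d-2A+3T$ copies of each of $X$ and $Z$. There are at most $10T$ rare goods.
- *Crumbs.* There are $A_{u_j}$ copies of $y_j$ for each $j\in[R]$, and fewer than $A$ crumbs in all.

Body goods and heads are called *common*.

**Checks.** We define additive integer functions of a set of common goods.

- **(C1)** For each level $u$: the number of level-$u$ goods, minus six times the number of heads $H_u$ and $H_{u+1}$.
- **(C2)** For each $j\in[R]$, each parity, and each $(r,s)\in G$: the quantity $N(r,s)-N(r,0)-N(0,s)+N(0,0)$. Here $N$ counts the body goods at levels of that parity according to their $j$th coordinate.
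- **(C3)** For each $j\in[R]$ and each residue modulo $3$: the sum of $\mathrm{lo}_j^u-\mathrm{hi}_j^{u-1}$ over $u\in[U+1]$ in that residue class. Here $\mathrm{lo}_j^u$ sums the column signs of the level-$u$ goods whose $j$th coordinate lies in a low column, and $\mathrm{hi}_j^u$ does the same for high columns.

List the checks as $\chi_1,\dots,\chi_\ell$, where $\ell=O(R)$. A good contributes at most $6$ in absolute value to each check.

Let $w_0$ equal $1/30$ on body goods, $24/30$ on $H_0$, and $18/30$ on the other heads. A set of common goods is *regular* if $w_0=1$ on it and all checks vanish. Put
$$w_1=w_0+\sum_{s=1}^{\ell}10^{-5s}\chi_s,\qquad\eta=10^{-5\ell}/2=2^{-O(R)}.$$
Every irregular set $S$ of at most $60$ common goods satisfies
$$|w_1(S)-1|\ge\eta.\tag{7}$$
Indeed, the first nonzero term among $w_0(S)-1,\ 10^{-5}\chi_1(S),\ 10^{-10}\chi_2(S),\dots$ exceeds twice the sum of all later terms in absolute value.

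Let $\phi_u=2^{u+1}-1$. For a level-$u$ body good $g$, set $f_j(g)=\phi_u/6$ if its $j$th coordinate is in a low column, and $f_j(g)=-\phi_u/3$ otherwise. Set $f_j=0$ on all other goods. In coordinate $j$, a row, a low column and a high column at level $u$ then contribute $0$, $\phi_u$ and $-2\phi_u$, respectively.

**Lemma 6.2.** *A regular set $S$ consists of one head $H_u$, six level-$u$ goods and, if $u\ge1$, six level-$(u-1)$ goods. We call $u$ its* shape. *In each coordinate $j$, each group of six forms a line, and $f_j(S)\in\{0,1\}$. If $f_j(S)=0$, these lines are rows. If $f_j(S)=1$ and $u\ge2$, the line at level $u-1$ is a high column.*

*Proof.* By (C1), $w_0(S)$ equals the number of heads, and the counts follow.

By (C2), the array $N$ of each group has the form $N(r,s)=\rho_r+\rho'_s$ with integer $\rho,\rho'$. Normalize $\min\rho=0$, so that both vectors are nonnegative. The entries of $N$ sum to $6$, so $N$ is a single line.

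The terms of (C3) with indices $u-1,u,u+1$ lie in different checks. The term $u+1$ shows that the level-$u$ line is not a high column. For $u\ge1$, the term $u$ shows that it is a low column exactly when the level-$(u-1)$ line is a high column. For $u\ge2$, the term $u-1$ shows that the latter line is not a low column.

Thus, unless all lines are rows, $f_j(S)$ is either $\phi_u-2\phi_{u-1}=1$ or $\phi_0=1$, and the second case requires $u\le1$. ∎

**Base value.** On common goods, let $w=w_1+\sum_j\kappa_jf_j$. Crumbs have $w=0$. Set
$$w(X)=1-\zeta,\qquad w(Z)=\zeta,\qquad w(a_i)=\omega+i\zeta/T,\qquad w(b_i)=\omega-i\zeta/T.$$
Here $1-2\omega$ is the $w_1$-value of twelve level-$U$ goods on which (C2) and (C3) vanish, so $\omega$ is close to $0.3$. Every common good has $w\ge1/40$, and every rare good has $w\ge\zeta$.

**Agents.** For $t\in[R]$, there are $n_t=A/2^{t+3}$ agents of type $t$. The remaining agents have type $0$. Let $\bar f_j$ be the restriction of $f_j$ to levels at most $3R$, and let $\delta=d^{-3}$. The valuation $v_t$ of type $t$ is
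$$w-2\kappa_R\sum_{j\in[R]\setminus\{t\}}\bar f_j,$$
with three changes:

- $v_t(y_j)=\delta$ for $j\le t$, and $v_t(y_j)=\delta^{1+j-t}$ for $j>t$;
- for each $j>t$, the value of $H_{u_j}$ is lowered by $v_t(y_j)$;
- for $t\ge1$, $v_t(X)=1+\kappa_t-q_t\delta$.

All values are positive. All crumbs together are worth less than $d^{-2}<\kappa_1$.

**Lemma 6.3.** *An agent of type $t$ has MMS at least $1+\kappa_t$. Moreover, $w(M)=d$.*

*Proof.* Suppose first that $t\ge1$. Let $\mathbb Z_6$ act on labels by shifting the row index in coordinate $t$ and the column index in every other coordinate. The orbits divide level $u$ into groups of six. Each group forms a column in coordinate $t$ and a row in all other coordinates. Each column occurs in $A_u/4$ groups.

Give each $H_u$ a level-$u$ group with a low column. If $u\ge1$, also give it a level-$(u-1)$ group with a high column of the same sign. The resulting sets are regular, with $f_t=1$ and $f_j=\bar f_j=0$ for $j\ne t$. For each $j>t$, add one $y_j$ to every set of shape $u_j$. This gives $2A-4T$ bundles of value $1+\kappa_t$.

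Pair the remaining $2T$ groups of level $U$ so that their signs cancel. Add $b_i$ and $a_{i+2^t}$ to the $i$th pair, taking indices modulo $T$. In the $2^t$ cases where the index wraps around, also add a copy of $Z$. Each of these $T$ bundles has value
$$1-4\phi_U\kappa_t+2^t\zeta/T=1+4\kappa_t.$$

Finally, give $q_t$ copies of $y_t$ to each of $2^t$ copies of $X$, and give one $Z$ to every other $X$. We obtain $d$ bundles in total, each worth at least $1+\kappa_t$.

For type $0$, use rows in all coordinates, add all crumbs to their corresponding shapes, pair $a_i$ with $b_i$, and pair every $X$ with a $Z$. Each of the $d$ bundles has $v_0=w=1$. ∎

### 6.2 Proof of Theorem 6.1

Call a type-$t$ agent *satisfied* if she receives value at least $1+\kappa_t$. Suppose that an allocation leaves exactly $k$ agents unsatisfied. By Lemma 6.3 it suffices to show $k=\Omega(R)$, so assume $k\le R$. Since $w(M)=d$,
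$$\sum_{i\text{ satisfied}}\big(w(B_i)-1\big)\le k.\tag{8}$$

**Almost all bundles are regular.** The *core* of a bundle is what remains after removing its crumbs. We classify the bundles of satisfied agents.

(a) *The core is a single $X$.* The owner has type $t\ge1$ and holds at least $q_t\ge q_1$ crumbs. There are at most $A/q_1=2^{O(R)}$ such bundles. Each contributes $-\zeta$ to (8).

(b) *The core contains $X$ and another good.* Then $w\ge1$.

(c) *The core contains a rare good but no $X$.* If it has more than $100$ goods, then $w\ge1$. Otherwise $w\ge1-O(\kappa_RR\,2^{3R})$, by the definition of $v_t$. There are at most $10T$ such bundles. Their total contribution to (8) is therefore at least $-O(R\,2^{-R})=-o(1)$.

(d) *The core is regular.* Then $w\ge1$ by Lemma 6.2.

(e) *The core is an irregular set of common goods.* If it has more than $60$ goods, then $w>3/2$. Otherwise both $v_t$ and $w$ of the bundle are within $2^{O(R)}/d<\eta/2$ of $w_1$ of the core. Since $v_t\ge1$, inequality (7) gives $w\ge1+\eta/2$.

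By (8), there are only $2^{O(R)}$ bundles of kind (e).

Call a bundle *normal* if it is of kind (d) and its shape is at most $3R$. Fewer than $A2^{-3R}$ heads belong to larger shapes. Hence all but $O(A2^{-3R})$ agents hold normal bundles. Each normal bundle has $w\ge1$, and each good other than a crumb has $w\ge\zeta$. The number $\sigma$ of common goods outside normal bundles is therefore also $O(A2^{-3R})$.

**Normal bundles reveal their owners.** To an owner of type $t$, the core of a normal bundle is worth
$$1+\sum_j\kappa_jf_j-2\kappa_R\sum_{j\ne t}f_j,$$
minus any deduction for its head. Crumbs add less than $\kappa_1$. Satisfaction therefore forces $f_j=0$ for $j\ne t$, and $f_t=1$ if $t\ge1$. In particular, the bundle has $w=1+\kappa_t$.

If its shape is $u_j$ with $j>t$, it must also contain crumbs worth at least $v_t(y_j)$. All crumbs of index greater than $j$ together are worth less than this. So it contains a crumb of index at most $j$.

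**Each type holds few bundles of each shape.** Fix $t\ge1$ and $2\le u\le2R$. Let $N_{t,u}$ be the number of normal bundles of shape $u$ held by type $t$.

The sum of $f_t$ over all body goods of level less than $u$ is zero. By Lemma 6.2, normal bundles of other types contribute nothing to this sum. A normal bundle of type $t$ contributes $1$ if its shape is below $u$, contributes $-2\phi_{u-1}$ if its shape is $u$, and contributes $0$ otherwise. Each remaining good contributes at most $\phi_{u-1}$. Thus $2\phi_{u-1}N_{t,u}\le n_t+\sigma\phi_{u-1}$, and
$$N_{t,u}\le n_t2^{-u}+\sigma.\tag{9}$$

**There are no bundles of kind (a).** Consider the $A_{u_j}$ heads $H_{u_j}$. At most $\sigma$ lie outside normal bundles. By (9), at most $q_j/4+R\sigma$ lie in normal bundles of types $j,\dots,R$. Each of the others lies in a normal bundle that contains a crumb of index at most $j$.

There are exactly $A_{u_j}$ copies of $y_j$. Summing over $j\le t$, the number of crumbs of index at most $t$ outside normal bundles is at most
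$$\sum_{j\le t}\big(q_j/4+(R+1)\sigma\big)\le q_t/2+O(R^2A2^{-3R})<q_t.$$
Crumbs of larger index are worth less than $\delta$ in total to type $t$. A type-$t$ bundle of kind (a) would thus need $q_t$ crumbs of index at most $t$, so none exists.

**The final count.** For each $t\in[R]$, at least $n_t-O(A2^{-3R})\ge n_t/2$ agents of type $t$ hold normal bundles. Each contributes $\kappa_t$ to (8). The only negative contributions come from kind (c). Therefore
$$k\ \ge\ \sum_{t=1}^R\frac{n_t\kappa_t}2-o(1)\ =\ \frac{R}{3200}-o(1)\ =\ \Omega(\log d).\qquad∎$$

### 6.3 Discussion

The exponent $3/2$ comes from balancing two costs. If linked ports may differ in weight by a factor $2^\lambda$, local rounding costs $O(\lambda\log n)$ and the lists cost $O(\log^2n/\lambda)$. The lower bound loses only a constant at each scale. The exact order of $k(n)$ remains open.

Our upper bound uses optimal partitions and a fixed-point theorem. It would be interesting to attain it in polynomial time, as Huang and Zhou [15] do for their multiplicative guarantee, and to find the corresponding bounds for chores.

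## References

[1] H. Akrami, J. Garg, E. Sharma, S. Taki. Improving approximation guarantees for maximin share. EC, 2024.

[2] S. Barman, S. K. Krishnamurthy. Approximation algorithms for maximin fair division. *ACM Trans. Econ. Comput.*, 2020.

[3] S. Bouveret, M. Lemaître. Characterizing conflicts in fair division of indivisible goods using a scale of criteria. *Auton. Agents Multi-Agent Syst.*, 2016.

[4] E. Budish. The combinatorial assignment problem: approximate competitive equilibrium from equal incomes. *J. Political Economy*, 2011.

[5] I. Doron-Arad. Additive Ω(log* OPT) gap for bin packing with three items per bin. arXiv:2611.09447.

[6] F. Eisenbrand, D. Pálvölgyi, T. Rothvoß. Bin packing via discrepancy of permutations. *ACM Trans. Algorithms*, 2013.

[7] T. Ezra, T. Garbuz. Fair share allocations for almost all agents. arXiv:2609.33234.

[8] T. Ezra, T. Garbuz. Improved impossibility bounds for maximin share allocations. arXiv:2609.15085.

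[9] U. Feige, V. Grinberg. Almost-MMS allocations with small agent redundancy. arXiv:2611.05360.

[10] U. Feige, V. Grinberg. Approximate MMS allocations for large number of agents. arXiv:2611.33051.

[11] U. Feige, V. Grinberg. Asymptotic inapproximability bounds for MMS allocations. arXiv:2612.06238.

[12] U. Feige, A. Sapir, L. Tauber. A tight negative example for MMS fair allocations. WINE, 2021.

[13] R. Hoberg, T. Rothvoss. A logarithmic additive integrality gap for bin packing. SODA, 2017.

[14] H. Hosseini, A. Searns, E. Segal-Halevi. Ordinal maximin share approximation for goods. *J. Artif. Intell. Res.*, 2022.

[15] X. Huang, S. Zhou. A strongly polynomial-time 7/9-approximation algorithm for maximin share allocations. arXiv:2511.13056.

[16] N. Karmarkar, R. M. Karp. An efficient approximation scheme for the one-dimensional bin-packing problem. FOCS, 1982.

[17] D. E. Knuth. Two-way rounding. *SIAM J. Discrete Math.*, 1995.

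[18] D. Kurokawa, A. D. Procaccia, J. Wang. Fair enough: guaranteeing approximate maximin shares. *J. ACM*, 2018.

[19] Z. Lin, S. Liu, B. Tao, X. Wu, Y. Zhang. (1−ε)-MMS allocations. arXiv:2611.33052.

[20] OpenAI. Additive hardness and unbounded configuration gaps in bin packing. Preprint, github.com/openai/math, 2026.

[21] A. Prékopa. Logarithmic concave measures with application to stochastic programming. *Acta Sci. Math. (Szeged)*, 1971.

[22] V. Reis, T. Rothvoss. Vector balancing in Lebesgue spaces. *Random Structures & Algorithms*, 2023.

[23] T. Rothvoss. Approximating bin packing within O(log OPT · log log OPT) bins. FOCS, 2013.

[24] C. Schwerdtfeger. 1-out-of-5 maximin-share allocations always exist for four agents. arXiv:2607.18139.

[25] Z. Šidák. Rectangular confidence regions for the means of multivariate normal distributions. *J. Amer. Statist. Assoc.*, 1967.
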